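\documentclass[aps,pre,notitlepage]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Css}{C_{\mathrm{ss}}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bmm}{\mathbf{m}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{A Superdiffusive Light Cone for an Integrable Lattice Landau-Lifshitz Spin Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Simulations of the isotropic integrable lattice Landau-Lifshitz chain show spin correlations spreading as $x\sim t^{2/3}$, with tails that follow the Kardar-Parisi-Zhang scaling function. Recent rigorous work on isotropic integrable chains determines the width of the correlation, but not its tails. We prove a pointwise tail bound for the Hamiltonian dynamics at every inverse temperature $\beta>0$. For any $\eta>0$, the equilibrium spin correlation decays faster than every power of $|x|$ as soon as $|x|\ge t^{2/3+\eta}$. Thus it has neither power-law tails nor a ballistic precursor, although the quasiparticles of the chain move ballistically. All its spatial moments obey the upper bound expected from the dynamical exponent $3/2$, and a weak magnetization step melts only within the same cone. We do not identify the scaling function itself.
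\end{abstract}

\maketitle

\section{Introduction}

Transport in a one-dimensional Hamiltonian system is commonly classified by the equilibrium correlation of a conserved density, which at long times takes the form
\begin{equation}\label{scaling}
C(x,t)\simeq\chi\,(\Gamma t)^{-1/z}f\big((\Gamma t)^{-1/z}x\big).
\end{equation}
Here $\chi$ is the static susceptibility and $\Gamma$ sets the time scale. The exponent $z$ gives the width, while the scaling function $f$ carries finer information. Integrable systems have stable quasiparticles and normally show $z=1$.

Isotropic integrable magnets are different. For the integrable lattice Landau-Lifshitz (ILLL) chain \cite{ishimori}, the spin current was found to decay anomalously \cite{PZ}. Das, Kulkarni, Spohn and Dhar \cite{das} then simulated the spin correlation at $\beta=1$. They obtained $z=3/2$ and used the tails of $f$ to favor the stationary Kardar-Parisi-Zhang (KPZ) function \cite{PS} over a Gaussian. Similar agreement is seen in the quantum Heisenberg chain \cite{LZP} and in a discrete-time classical chain \cite{KP}, although it does not extend to all observables \cite{takeuchi}. The exponent is explained by large, slow solitons \cite{GV}.

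The width is now understood rigorously in the quantum chain. At infinite temperature the second moment of the spin correlation grows as $t^{4/3+o(1)}$; see Takasan \cite{takasan}, Cao, Yu and Li \cite{cao}, and the manuscripts cited in \cite{takasan}. For the tails there is a fluctuating-hydrodynamics argument predicting $\exp(-c|x|^3/t^2)$ \cite{KUD}, but we know of no proof of rapid decay. A second moment cannot provide one. Even if the correlation were known to be positive, it would only bound the weight beyond $x$ by $t^{4/3}/x^2$. The difficulty is that small solitons do travel distances of order $t$ and disturb the spins wherever they arrive. Their contribution has to cancel in the average.

In this paper we prove that it cancels to all orders in $1/x$. We change the initial state in a way that rotates the distant spin but is almost invisible to the fast solitons. Separately, we show that the slow solitons cannot report the change in time. The first step is in the spirit of the Mermin-Wagner argument \cite{MW}. It uses auxiliary spins, which also act on the spin current in the second-moment bounds of \cite{takasan}. Locating quasiparticles through a random Lax operator follows the approach of Aggarwal to the Toda lattice \cite{aggarwal}.

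Section~\ref{model} states the result and replaces the dynamics by a factorization problem. Section~\ref{growth} studies the growth of Lax products and confines the slow solitons. The theorem is proved in Sec.~\ref{corr}. Moments and step initial conditions are treated in Sec.~\ref{step}, and Sec.~\ref{conc} lists what remains open.

\section{The classical chain}\label{model}

We consider $N$ unit spins on a ring, with Hamiltonian and equations of motion
\begin{equation}\label{eom}
H=-\sum_j\log(1+S_j\cdot S_{j+1}),\qquad \dot S_j=J_j-J_{j-1},\qquad J_j=\frac{S_j\times S_{j+1}}{1+S_j\cdot S_{j+1}} .
\end{equation}
Initial data are drawn from $e^{-\beta H}$. The spin correlation is
\begin{equation}
\Css(x,t)=\lim_{N\to\infty}\langle S_x^{(z)}(0)\,S_0^{(z)}(t)\rangle_{\rm eq}.
\end{equation}
It is even in $x$, and the limit exists by Lemma~\ref{time} below. The infinite-volume dynamics was constructed in \cite{AKV}, but we shall not need it.

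\begin{theorem}
For all $\beta,\eta,M>0$ there is a constant $C$ such that
\begin{equation}\label{main}
|\Css(x,t)|\le C|x|^{-M}\qquad\text{whenever } t\ge1 \text{ and } |x|\ge t^{2/3+\eta}.
\end{equation}
\end{theorem}

\noindent{\it Conventions}. We may take $x$ large and positive. Fix an integer $j_*$ so large that
\begin{equation}\label{alpha}
t\le x^{3/2-20\alpha},\qquad \alpha=\frac1{2j_*+6}.
\end{equation}
Constants $c,C>0$ do not depend on $x$ and $t$. A quantity is \emph{polynomial} if it lies between $x^{-C}$ and $x^C$. A bound holds \emph{with high probability} (whp) if, for any prescribed $B$, its constants can be chosen so that it fails with probability at most $x^{-B}$. Polynomially many such bounds hold simultaneously whp.\medskip

\noindent{\it Lax factors}. Identify vectors with imaginary quaternions, and quaternions with $2\times2$ complex matrices. From now on $z$ denotes the spectral parameter. The factor with \emph{zero} $\nu$, $\Im\nu>0$, and \emph{axis} $a\in S^2$ is
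\begin{equation}
L_{\nu,a}(z)=z-\Re\nu-(\Im\nu)\,a .
\end{equation}
Its singular values are $|z-\nu|$ and $|z-\bar\nu|$. The Lax matrix of a spin $S$ is $L_{i,S}$. For $\nu\ne\nu'$ there is a unique exchange
\begin{equation}
L_{\nu',a'}L_{\nu,a}=L_{\nu,\tilde a}L_{\nu',\tilde a'},
\end{equation}
the kind of map on which \cite{KP} is based. It conserves $(\Im\nu)a+(\Im\nu')a'$ and commutes with rotations. It is therefore a rotation about this vector through an angle depending only on $a\cdot a'$. Hence it preserves the uniform measure, and also the sum of the two area forms weighted by $\Im\nu$ and $\Im\nu'$.

Fix finitely many zeros, among them $i$, with multiplicities. Let $T$ be a product of the corresponding factors, and let $e,f\in\mathbb C^2$ be unit vectors. We give the axes and $e,f$ the density proportional to $|T(i)e|^{2\beta}$ with respect to the uniform product measure.

A \emph{divisor} is an integer combination of symbols $[\nu]$. For each divisor $P$ between $0$ and the full multiplicity, exchanges produce a right factor $T_P$ of $T$ with zeros $P$. It is almost surely unique, since the kernel of $T(\nu)\neq0$ determines the rightmost factor with zero $\nu$. The points $P$ form a \emph{box}, with one Lax factor on each edge. Write $S(P)$ for the axis on the edge from $P-[i]$ to $P$, and $\bn_P$ for the unit vector along $T_P(i)e$. Since exchanges preserve the uniform measure, the box has two properties.\medskip

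\noindent(i) Along any increasing path, the next axis $a$ has conditional density proportional to $|L_{\nu,a}(i)\bn_P|^{2\beta}$. For consecutive spins this is $(1+S\cdot S')^\beta$, so every row of spins is a Gibbs chain. The law of the edges in a sub-box depends neither on its position nor on the size of the box.\medskip

\noindent(ii) Write $T=UT_P$. Relative to the product of their marginals, $(T_P,e)$ and $(U,f)$ have a bounded joint density, namely $|U(i)\bn_P|^{2\beta}$ divided by its average over $\bn_P$. Both marginals are rotation invariant. In upper bounds we may therefore rotate one side by an independent uniform rotation. In particular, a vector $v$ determined by one side and a matrix $V$ determined by the other satisfy
\begin{equation}\label{anti}
\mathrm{Prob}\big(|Vv|<\tau\|V\||v|\big)\le C\tau^2 .
\end{equation}

\noindent{\it Time as a direction in the box}. For an integer $q\ge1$, let $c_l=(-1)^{l+1}\binom ql/l$ for $1\le l\le q$, and $c_0=-\sum_{l\ge1}c_l<0$. These are the finite-difference weights for which $\sum_lc_lF(l\rho)=\rho F'(0)+O(\rho^{q+1})$. Define
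\begin{equation}\label{D}
D(\rho)=\sum_{l=0}^q m_l\,[i+l\rho],\qquad m_l=\lfloor c_lt/\rho\rfloor\ \ (l\ge1),\qquad \sum_lm_l=0 .
\end{equation}

\begin{lemma}\label{time}
For $t\ge1$, small $\varepsilon$, and an interior point $O$ of a sufficiently large box,
\begin{equation}
\limsup_{N\to\infty}\Big|\langle S_x^{(z)}(0)S_0^{(z)}(t)\rangle_{\rm eq}-\E\big[S^{(z)}(O+x[i])\,S^{(z)}(O+D(\varepsilon))\big]\Big|\le Ct\varepsilon^{1/15}.
\end{equation}
\end{lemma}

\begin{proof}
We use the B\"acklund maps of the ring \cite{KS}. Let $T=L_{i,S_N}\cdots L_{i,S_1}$, so that $e^{-H}\propto|\tr T(i)|^2$. For $\nu=i+\mu$ with $\mu$ real, choose $a_N$ so that the kernel of $L_{\nu,a_N}(\nu)$ is the eigenline of $T(\nu)$ whose eigenvalue has the smaller modulus. Exchange this factor through the ring, $L_{\nu,a_j}L_{i,S_j}=L_{i,S_j'}L_{\nu,a_{j-1}}$. Then $a_0=a_N$, and comparing coefficients gives
\begin{equation}\label{back}
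a_{j-1}=S_j+\mu\,\frac{2S_j\times a_j+\mu(a_j-S_j)}{|S_j+a_j|^2+\mu^2},\qquad S_j'=S_j+a_j-a_{j-1}.
\end{equation}
Put $(\Psi_\mu S)_j=S'_{j-1}$, and let $\Psi_\mu$ be the identity if the two moduli coincide.

The map $\Psi_\mu$ conjugates $T$, so it preserves $\tr T$ and $H$. It is symplectic, because the area forms of the $a_j$ cancel around the ring. It is injective, because the image of $L_{\nu,a_0}(\nu)$ is the dominant eigenline of the new product. Hence it preserves the Gibbs measure. Two such maps commute, since in either order they conjugate $T$ by the monic quadratic whose kernels are the two chosen eigenlines. By \eqref{back}, $\Psi_\mu S=S+\mu\dot S+O(\mu^2)$. So each $\Psi_\mu$ also commutes with the flow \eqref{eom}.

As $N\to\infty$, finitely many $S_j,a_j$ converge in law to the corresponding edges of a box. Indeed, a product of $k$ spin factors at $z=\nu$, normalized to unit determinant, has exponentially large norm (Lemma~\ref{mean} below). By \eqref{anti}, on the ring as in the box, the kernel line of $a_j$ then approaches the most contracted direction of the next $k$ factors as $k\to\infty$. Equal moduli have vanishing probability, because the contracted and expanded directions of $T(\nu)$ are fixed by opposite ends of the product. By invariance of the measure the argument can be iterated, and $\Psi_\mu$ becomes the translation by $[i+\mu]-[i]$.

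In this limit, each of $|S_j+a_j|$ and $|S_j+S_{j+1}|$ is less than $\tau$ with probability $O(\tau^2)$. If these quantities exceed $\mu^{1/10}$ near the origin, \eqref{back} gives $(\Psi_\mu S)_0=S_0+\mu\dot S_0+O(\mu^{3/2})$. The complementary event has probability $O(\mu^{1/5})$. Since $|a_{j-1}-S_j|\le C\mu/|S_j+a_j|$, H\"older's inequality with exponent $3/2$ bounds its contribution by $C\mu^{16/15}$. The same splitting, together with stationarity, gives $\E|J_0(\tau)-J_0(0)|\le C\mu^{1/15}$ for $\tau\le\mu$. Thus
\[
\limsup_{N\to\infty}\E|(\Psi_\mu S)_0-S_0(\mu)|\le C\mu^{16/15}.
\]
All the maps commute and preserve the measure, so these errors add over the $O(t/\varepsilon)$ steps of $\prod_l\Psi_{l\varepsilon}^{m_l}$. The total time is $\sum_lm_ll\varepsilon=t+O(\varepsilon)$, which proves the lemma.
\end{proof}

We put $\rho_k=x^{-1/2-k\alpha}$ and $\varepsilon=\rho_{k_*}$, with $k_*$ fixed so large that $t\varepsilon^{1/15}\le x^{-M}$. We then fix $q$ so large that $t\varepsilon^{-1}x^{-(q+1)\alpha}\le1$.

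\section{Growth of Lax products}\label{growth}

We work in a box with polynomially many factors, containing all the zeros used below. Base points are placed in its interior, with at least $x$ spins below them. Introduce the disk variables
\[
w=\frac{z-i}{z+i},\qquad \omega=\frac{\nu-i}{\nu+i},\qquad s=1-|w|^2,\qquad s'=1-|\omega|^2,\qquad \theta=\arg w,
\]
and
\[
b=\frac{|z-\nu|}{|z-\bar\nu|},\qquad \delta=1-b^2=\frac{ss'}{|1-w\bar\omega|^2}.
\]
After division by $z+i$, each factor is affine in $w$. A point or curve in $|w|\le2$ is \emph{regular} if it has polynomial distance from the zeros of $\det T$.

For a divisor $\Delta$ and a base point $P$, define
\begin{equation}
\Phi_P=\log\frac{|T_Pe|}{|\det T_P|^{1/2}},\qquad Q_\Delta=\Phi_{P+\Delta}-\Phi_P,\qquad W_\Delta=T_{P+\Delta}T_P^{-1}.
\end{equation}
A hat denotes normalization to unit determinant. The function $Q_\Delta$ is continuous in the closed disk away from the points of $\Delta$, vanishes on $|w|=1$, and satisfies $Q_\Delta\le\log\|\hat W_\Delta\|$. It is additive in $\Delta$ when base points are chosen consecutively. All estimates are uniform in the base point, which we suppress.

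Informally, $Q_\Delta(w)$ divided by the Lyapunov exponent is the displacement of the solitons with spectral parameter $w$ relative to $\Delta$. The slow solitons relevant to spin transport lie near $w=1$.

\subsection{Mean and fluctuations}

\begin{lemma}\label{mean}
There is a function $G(w,\nu)$, depending only on $(s,s',\delta)$, such that for every divisor $E\ge0$ and $w$ at polynomial distance from its points and from $0$, whp
\begin{equation}\label{conc1}
\Big|Q_E-\sum_{\nu\in E}G(w,\nu)\Big|\le1+C\Big[\log x\sum_{\nu\in E}\big(\log^2b+\log^2|w|\big)\Big]^{1/2}.
\end{equation}
One has $G=\frac12\log(1/b)+O(1)$ and $\gamma(w):=G(w,i)\ge s^2/24$. If $s\le\frac12$ and $\delta\le0.9$, then
\begin{equation}\label{Gb}
c\delta^2-C(ss')^2\le G\le C\delta^2,\qquad|\partial_\delta G|\le C\delta .
\end{equation}
For $s\le\frac12$ and small real $\mu$,
\begin{equation}\label{dip}
G(w,i+\mu)=\gamma(w)+\mu\lambda(s)\sin\theta+O(\mu^2),\qquad|\lambda(s)|\le Cs^2 .
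\end{equation}
\end{lemma}

\begin{proof}
Let $\bmm$ be the unit vector along $T_P(w)e$, and $u$ its squared component along the kernel of $L_{\nu,a}(\nu)$. The increment of $\Phi$ across this edge is
\begin{equation}\label{inc}
\tfrac12\log(1-\delta u)-\tfrac14\log(1-\delta),
\end{equation}
which is at most $\frac12|\log b|$ in modulus. Along an increasing path, $v=|\langle\bn,\bmm\rangle|^2$ is a Markov chain. After a spin step $v=(1-u)/(1-su)$, and by (i) the laws of $u$ for any two initial states overlap by a fixed amount. Each spin step therefore contracts total variation by a fixed factor.

For spin steps, the stationary densities of $v$ and $u$ are proportional to $(1-sv)^{-\beta-2}$ and $(1-su)^\beta$. One implication is the change of variables just given. The other follows by taking $A=1-s\,\bmm\bmm^\dagger$ in
\[
\int\langle\bn,A\bn\rangle^{-\beta-2}|\langle\bn',\bn\rangle|^{2\beta}\,d\bn\ \propto\ \langle\bn',A^{-1}\bn'\rangle^\beta,
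\]
which is a Gaussian integral over $\mathbb C^2$ written in polar coordinates.

Every base point can be reached by a path ending in $x$ spins, so $v$ is stationary up to $O(e^{-cx})$. Define $G$ as the stationary mean of \eqref{inc}. The density $\pi$ of $u$ is then the spherical convolution of the normalized kernels $(1-sv)^{-\beta-2}$ and $(1-s'u)^\beta$. It is bounded, which gives the first estimate on $G$. For $\pi=1$ the mean is $\delta^2/24+\dots$, a series with positive coefficients. For spins, $\pi$ decreases in $u$, so $\gamma\ge s^2/24$. For $s\le\frac12$ one has $\pi=1+O(ss')$, and $ss'\le4\delta$; this gives \eqref{Gb}. If $\nu=i+\mu$, then $s'=1-O(\mu^2)$ and $\delta=s(1-\mu\Im w)+O(\mu^2)$. The second kernel is Lipschitz in $s'$ in the $L^1$ norm, and \eqref{dip} follows.

For \eqref{conc1}, alternate the factors of $E$ with spins. By contraction, each increment of the Doob martingale is bounded by a geometrically weighted sum of the subsequent bounds on \eqref{inc}. Apply Azuma's inequality, and subtract the same estimate for the row of added spins.
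\end{proof}

\subsection{A maximum principle}

\begin{lemma}\label{level}
(a) On a regular circle, arc or segment, whp $|\Phi_P(w)-\Phi_P(w')|\le x^C|w-w'|^{1/3}$.

(b) Let $\rho$ be polynomial. The following holds whp. If $\mathcal K$ is a compact connected subset of $\{|w|\le1,\ Q_\Delta=\Lambda\}$ whose diameter and distance from the points of $\Delta$ are at least $\rho$, then $\|\hat W_\Delta\|\le x^Ce^{|\Lambda|}$ within distance $x^{-C}$ of $\mathcal K$.
\end{lemma}

By (a) and a fine net, pointwise whp bounds on $Q_\Delta$ hold uniformly along regular curves.

\begin{proof}
Put $\psi_P^+=T_Pe$ and $\psi_P^-=\adj(TT_P^{-1})f$, regarded as polynomials in $w$. Differentiate these products factor by factor and apply \eqref{anti} to each term. At regular points this gives
\begin{equation}\label{der}
\E\big(|\partial_w\psi_P^\pm|/|\psi^\pm_P|\big)^{3/2}\le x^C .
\end{equation}
Markov's inequality and H\"older's inequality along the curve prove (a).

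The Wronskian $\mathcal W=\det(\psi_P^+,\psi_P^-)=\det(Te,f)$ does not depend on $P$. Let $\zeta_P=|\mathcal W|/(|\psi^+_P||\psi^-_P|)$ be the sine of the angle between the two vectors. The matrix $\hat W_\Delta$ stretches $\psi^+_P$ by $e^{Q_\Delta}$ and $\psi^-_P$ by $e^{-Q_\Delta}\zeta_P/\zeta_{P+\Delta}$. Hence
\begin{equation}\label{WQ}
\|\hat W_\Delta\|\le Ce^{|Q_\Delta|}\big(\zeta_P^{-1}+\zeta_{P+\Delta}^{-1}\big).
\end{equation}

Cover the disk by a square grid of regular lines with polynomial spacing $h$. If $\zeta_P<\tau$ somewhere on a line, then either $\zeta_P\le2\tau$ at its endpoint, or $\int 1_{\zeta_P\le2\tau}|d\zeta_P|\ge\tau$. By (ii) and \eqref{der}, the integral has mean at most $\tau^2x^C$. So for a suitable polynomial $\tau$, whp both sines in \eqref{WQ} exceed $\tau$ on the whole grid. In a cell containing no zero of $\mathcal W$, the function $\log(1/\zeta)$ is subharmonic, so the same bound holds inside. At most $\deg\mathcal W$ cells are exceptional.

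Write $\|\hat W_\Delta\|=\|Y\|/|\det Y|^{1/2}$, where $Y$ is a matrix polynomial whose determinant vanishes only at the points of $\Delta$ and their reflections. Let $d\le x^C$ bound the degrees of $Y$ and $\mathcal W$, and put $r_1=\rho/10d$. Let $w_0$ be within $r_0$ of $\mathcal K$, where $r_0$ and $h$ are chosen so that $r_0+2dh\le r_1/d^2$. On the disk $|w-w_0|\le r_1$, $|\det Y|$ varies by a bounded factor.

For all $r\in[0,r_1]$ outside a set of measure $r_1/d^2$, the circle $|w-w_0|=r$ meets $\mathcal K$ in a non-exceptional cell. There \eqref{WQ} gives $\|\hat W_\Delta\|\le Ce^{|\Lambda|}/\tau$. In each entry of $Y$, replace every root by its distance from $w_0$. The resulting polynomial in $r$ is no larger in modulus than the entry is on the circle of radius $r$, and it has the same modulus at $r=0$. By Remez's inequality \cite{BE}, a polynomial of degree $d$ bounded by $1$ on $[0,r_1]$, outside a set of measure $r_1/d^2$, is bounded by an absolute constant on all of $[0,r_1]$. This proves (b).
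\end{proof}

We shall use one fact of plane topology \cite{newman}: if a compact set separates two points, then so does one of its connected components. A connected set separating two connected sets of diameter at least $\rho$ has itself diameter at least $\rho$, since its convex hull contains one of them.

\begin{lemma}\label{max}
Let the points of $\Delta$ lie inside a circle $|w|=R$, at polynomial distance from it, and let $w_0$ be regular with $R<|w_0|\le1$. Whp, if $Q_\Delta<0$ on the circle, then $Q_\Delta(w_0)\le C\log x$.
\end{lemma}

\begin{proof}
Suppose $Q_\Delta(w_0)>2$. By Lemma~\ref{level}(a), $Q_\Delta>1$ on an arc of polynomial length through $w_0$. The set $\{Q_\Delta=1\}$ in the annulus separates this arc from both boundary circles. Choose one separating component for each circle. Both have polynomial diameter, so $\log\|\hat W_\Delta\|\le C\log x$ on them by Lemma~\ref{level}(b). Together they enclose $w_0$ in a subdomain of the annulus. There $\log\|\hat W_\Delta\|$ is subharmonic, and it dominates $Q_\Delta$.
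\end{proof}

\subsection{Confinement of the slow solitons}

Put $\kappa=x^{-1/2+2\alpha}$ and $y=\lceil x^{1-\alpha}\rceil$. We call $\{|z|=1/\kappa,\ \Im z\ge0\}$ the \emph{slow arc}. On it, $s$ and $|\theta|$ are $O(\kappa)$.

\begin{lemma}\label{slow}
Whp, on the slow arc,
\begin{equation}\label{goal}
Q_{D(\varepsilon)}\le C(\log x+ys^2).
\end{equation}
\end{lemma}

\begin{proof}
We split $D(\varepsilon)$ into a bounded number of divisors and prove the bound \eqref{goal} for each. By \eqref{conc1} and \eqref{Gb}, it holds for $y[i]$.\medskip

\noindent{\it Step 1: small time steps}. Let $\rho=\rho_k$ with $0\le k<k_*$, and let
\[
\Delta=D(\rho_{k+1})-D(\rho_k)=E^+-E^-,\qquad E^\pm\ge0.
\]
Each of $E^\pm$ has $d\le Ctx^\alpha/\rho$ points. Choose regular circles about $w=0$ with radii $R_1\asymp x^\alpha\rho$ and $R_2\asymp x^{2\alpha}\rho$.

Let $B_\pm$ be the product of the factors leading from $P-E^-$ to $P-E^-+E^\pm$, each divided by $z-\bar\nu$. Put $\bn=\bn_{P-E^-}$ and $f_\pm(w)=\log|B_\pm(w)\bn|$. By (i), the axes have density proportional to $e^{2\beta f_\pm(0)}$. The function $Z(\delta)=\int_0^1(1-\delta u)^\beta du$ is Lipschitz and bounded below on $[0,1]$, and $1-\delta=O(R_2^2)$ for $|w|\le12R_2$. For such $w$,
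\begin{equation}
\E\,e^{2\beta[f_\pm(w)-f_\pm(0)]}=\prod_{\nu\in E^\pm}\frac{Z(\delta(w,\nu))}{Z(\delta(0,\nu))}\le e^{CdR_2^2},\qquad dR_2^2\le Cx^{1-15\alpha}.
\end{equation}
Jensen's inequality on the circle $|w|=12R_2$ and subharmonicity give, whp, $f_\pm-f_\pm(0)\le Cx^{1-15\alpha}$ for $|w|\le6R_2$.

For the lower bound we use the minimum modulus theorem \cite{levin}. If $F$ is analytic with $F(0)=1$ and $|F|\le e^\Lambda$ in $|w|\le6R$, then $\log|F|\ge-C\Lambda\log(1/\tau)$ in $|w|\le R$, outside disks of total radius $\tau R$. Apply it to $\langle B_\pm(0)\bn,B_\pm(w)\bn\rangle/|B_\pm(0)\bn|^2$ with polynomial $\tau$. The proof of Lemma~\ref{level}(a) applies to $f_\pm$ and removes the exceptional disks from our two circles. On both circles, therefore, $f_\pm=f_\pm(0)+O(x^{1-14\alpha})$ whp.

By \eqref{anti}, whp
\[
Q_\Delta=f_+-f_--\tfrac12\Big(\sum_{E^+}-\sum_{E^-}\Big)\log b+O(\log x).
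\]
The sum of logarithms is $O(\log x)$. Indeed, its two finite-difference approximations have the same leading term, their errors are $O(t\rho^{-1}x^{-(q+1)\alpha})=O(1)$, and rounding the $m_l$ costs $O(\log x)$. Thus, on both circles,
\begin{equation}\label{flat}
Q_\Delta=\Lambda+O(x^{1-14\alpha}),\qquad \Lambda=f_+(0)-f_-(0).
\end{equation}

We claim that $\Lambda\le x^{1-13\alpha}$ whp. Since $\gamma=\frac12\log(1/|w|)+O(1)$, we have $\gamma(R_2)/\gamma(R_1)\le1-2c_1$ for some fixed $c_1>0$. Suppose the claim fails, and choose an integer $n$ with $n\gamma(R_1)=(1+c_1)\Lambda+O(\log x)$. It is at most polynomial, so the preceding lemmas hold simultaneously for all its possible values. By \eqref{conc1} and \eqref{flat}, $Q_{\Delta-n[i]}<0$ on the inner circle. Lemma~\ref{max} at a point of the outer circle gives
\[
\Lambda\le n\gamma(R_2)+o(\Lambda)\le(1-c_1)\Lambda+o(\Lambda),
\]
a contradiction.

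Consequently $Q_{\Delta-y[i]}<0$ on the inner circle. A second application of Lemma~\ref{max} proves \eqref{goal} for $\Delta$.\medskip

\noindent{\it Step 2: large solitons}. It remains to treat $E_0=D(\rho_0)$. For $1\le j\le j_*$, let $s_j=x^{-j\alpha}$, so that $s_{j_*}=x^{-1/2+3\alpha}\gg\kappa$. Ring $j$ is the circle $s'=s_j$, and $\Gamma_j$ is the circle $s=s_j/2$. For $\nu$ on ring $j$ and $s\le s_j/2$,
\[
\delta\le0.9,\qquad\delta\asymp\frac{ss_j}{s_j^2+\varphi^2},
\]
where $\varphi$ is the angle between $w$ and $\omega$.

Let $E_j$ be a divisor on ring $j$ that approximates the signed density $\lambda_j\sin\theta'\,d\theta'$, with bounded error on every arc. By \eqref{Gb}, $G$ has bounded variation along the ring. The mean in \eqref{conc1} for $E_j$ is therefore $\lambda_jk_j(s)\sin\theta+O(1)$, where
\[
k_j(s)=\int G\cos\varphi\,d\varphi,\qquad|k_j(s)|\le Cs^2/s_j,\qquad k_j(s_j/2)\ge cs_j .
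\]
By \eqref{dip}, the mean for $E_0$ is $t\lambda(s)\sin\theta+O(1+t\rho_0)$. Choose the $\lambda_j$ successively so that the $\sin\theta$ terms of $E_{j-1}$ and $E_j$ agree on $\Gamma_j$. The bounds on $k_j$ then give $|\lambda_j|\le Cts_j$. Consequently, for $j\geq1$ and $s\le s_j/2$, the sum inside the square root of \eqref{conc1}, taken over both signs of $E_j$, is at most
\begin{equation}\label{var}
C\big[1+ts^2(|\sin\theta|+s_j)\big].
\end{equation}
For $E_0$ it is at most $Cs^2t/\rho_0$.

Put $\mu_j=ys_j(s_j+|\sin\theta|)$, which is at least $x^{5\alpha}$. By \eqref{alpha},
\[
t\rho_0\le x^{1-20\alpha},\qquad t/\rho_0\le x^{2-20\alpha},\qquad tx^\alpha/s_j\le x^{2-22\alpha}.
\]
Together with \eqref{conc1} and \eqref{var}, these show that $Q_{E_{j-1}-E_j}=o(\mu_j)$ on $\Gamma_j$ whp.

Let $F_j$ be $y[i]$ plus a divisor on ring $j$ approximating the density $y|\sin\theta'|\,d\theta'$. By \eqref{conc1} and \eqref{Gb}, whp $Q_{F_j}\ge c\mu_j$ on $\Gamma_j$. On the slow arc $|\sin\theta|\le s_j$, so $F_j$ satisfies \eqref{goal}. Lemma~\ref{max}, applied to $E_{j-1}-E_j-F_j$, now proves \eqref{goal} for $E_{j-1}-E_j$.

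Finally, $E_{j_*}$ satisfies \eqref{goal} directly. On the slow arc both its mean and \eqref{var} are at most $C(1+ts_{j_*}s^2)$, and $ts_{j_*}\le y$. Adding all the pieces proves the lemma.
\end{proof}

\section{Equilibrium dynamical correlations}\label{corr}

\subsection{A contour that avoids the slow solitons}

Let $x_1=\lfloor x/2\rfloor$ and $P_0=O+x_1[i]$. We take $P_0$ as base point and consider
\[
\Delta=D(\varepsilon)-x_1[i]\qquad\text{and}\qquad\Delta=D(\varepsilon)-(x_1+1)[i].
\]
These lead to the two ends of the edge carrying $S(O+D(\varepsilon))$. Call a point of $\Delta$ positive or negative according to its coefficient. The point $i$ is negative.

\begin{lemma}\label{cut}
Whp there is a Lipschitz function $\phi:\mathbb C\to[0,1]$ with $\phi(\bar z)=\phi(z)$ and the following properties. It equals $1$ near the positive points. It vanishes near the negative points and for $|z|\ge2/\kappa$. On the support of $\nabla\phi$, both $|\nabla\phi|$ and $\|\hat W_\Delta\|$ are at most $x^C$.
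\end{lemma}

\begin{proof}
By \eqref{conc1}, a row of $x_1$ or $x_1+1$ spins has $Q\ge cxs^2-C\log x$ on the slow arc. Since $y\ll x$, Lemma~\ref{slow} gives $Q_\Delta\le\Lambda-1$ there, with $\Lambda=C\log x$. On the real axis $Q_\Delta=0$.

On the circle $|z-i-l\varepsilon|=c_2\varepsilon$, Lemma~\ref{mean} and $\sum_lm_l=0$ give
\[
Q_\Delta=\tfrac12m_l\log(1/c_2)+O(t/\varepsilon),
\]
where the implied constant does not depend on $c_2$. Since $|m_l|\asymp t/\varepsilon$, a small fixed $c_2$ makes $Q_\Delta>\Lambda$ around the positive points and $Q_\Delta<0$ around the negative ones.

Remove these small disks from the half-disk $\{|z|\le1/\kappa,\ \Im z\ge0\}$. In what remains, $\{Q_\Delta=\Lambda\}$ separates each positive disk from each negative disk and from the exterior of the half-disk. For each such pair choose a separating component $\mathcal K$. It has polynomial diameter, so Lemma~\ref{level}(b) applies. Take a cutoff equal to $1$ on the side of $\mathcal K$ containing the positive disk, and falling to $0$ within distance $x^{-C}$. For each positive disk take the minimum of its cutoffs, and then take the maximum over positive disks. Extend the result to $\Im z<0$ by reflection, using $\|\hat W_\Delta(\bar z)\|=\|\hat W_\Delta(z)\|$.
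\end{proof}

\subsection{A rotation that the fast solitons do not see}

Let $g$ be the unit quaternion along the first coordinate axis. Conjugation by $g$ reverses $S^{(z)}$. Put $\sigma=x^{-1/2+\alpha}$, and let $K$ be a product of $r=r_0\lceil\log^2x\rceil$ factors with independent uniform axes and zeros
\[
\nu_k=i(1+k/x)/\sigma,\qquad1\le k\le r .
\]

\begin{lemma}\label{couple}
For every integer $p\geq1$ there are an $r_0$ and a coupling of $K$ with a copy $\tilde K$ such that, whp, $\xi=K^{-1}g^{-1}\tilde K$ satisfies $\|\xi^{\pm1}-1\|\le Cx^{-p\alpha}$ for $|z|\le2/\kappa$.
\end{lemma}

\begin{proof}
Set $\zeta=\sigma z$, so that $|\zeta|\le2x^{-\alpha}$. Consider the connected Lie group $\mathcal G$ of power series in $\zeta$, modulo $\zeta^p$, with real quaternion coefficients and unit determinant. Up to a perturbation of order $r/x$, our normalized factors are the elements of
\[
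X=\{(\zeta-a)/\sqrt{1+\zeta^2}:a\in S^2\}.
\]
This set is closed under inversion. The subgroup generated by $X\cdot X$ is arcwise connected, and hence a Lie subgroup \cite{yamabe}. Varying $a$ shows that its Lie algebra contains $u(\zeta v\pm a\times v)$ for all $v\perp a$, where $u=(1+\zeta^2)^{-1}$. It therefore contains $uv$ and $\zeta uv$ for all $v\in\mathbb R^3$. Brackets multiply the scalar coefficients, and $(1-u)^p=0$ modulo $\zeta^p$. So the subgroup is all of $\mathcal G$.

Some power of $X$ thus has positive Haar measure. By Sard's theorem the corresponding product map has a regular point. Appending further factors, we find a common length $r_0$ for which each of $1,g,g^2,g^3$ is the image of a regular point. The law of a product of $r_0$ factors then dominates $c\pi_0$, where $\pi_0$ is a probability measure invariant under left multiplication by $g$. This remains true under the small perturbation of the zeros.

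Split $K$ into blocks $K_b$ of length $r_0$, ordered from the right. Each block is drawn from the component $\pi_0$ with probability $c$. Before the first block for which this happens, set $\tilde K_b=K_b$. At that block, choose $\tilde K_b$ with $\hat{\tilde K}_b=g\hat K_b$ modulo $\zeta^p$. Afterwards, set $\tilde K_b=gK_bg^{-1}$. Then $\tilde K$ has the law of $K$, and no such block occurs with probability at most $(1-c)^{\log^2x}$.

On success, $\xi$ is the conjugate of $1+O(\zeta^p)$ by the product of the earlier blocks. That product has normalized norm at most $e^{Cr|\zeta|}\le C$.
\end{proof}

\subsection{Proof of the theorem}

Write $\Delta=E^+-E^-$; the positive part $E^+$ is the same for both choices of $\Delta$. Follow an increasing path from $P_0$ that adds first the zeros $\nu_k$, then $\ell=x-x_1$ spins, and then $E^+$. Denote its product by $U=U'K$. The two spins of Lemma~\ref{time},
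\[
S_{\rm near}=S(O+D(\varepsilon)),\qquad S_{\rm far}=S(O+x[i]),
\]
are functions of $T_{P_0}$ and $U$.

Let $\bn'$ span the image, at $z=i$, of the first spin factor in $U'$. Then $|U(i)\bn_{P_0}|=|U'(i)\bn'|\,|\langle\bn',K(i)\bn_{P_0}\rangle|$. By (i), the true law therefore has density
\begin{equation}
\varrho=\mathrm{const}\cdot|\langle\bn',\hat K(i)\bn_{P_0}\rangle|^{2\beta}\le C
\end{equation}
with respect to a reference law $\E_0$. Under $\E_0$, the three pieces $(T_{P_0},e)$, $K$ and $U'$ are independent, $K$ has uniform axes, and $U'$ is invariant under rotations.

Keep $(T_{P_0},e)$ and replace $U$ by
\begin{equation}
\tilde U=(gU'g^{-1})\tilde K=gU\xi .
\end{equation}
This preserves the reference law. We mark quantities of the new configuration by a tilde and compare them with the old ones.\medskip

\noindent{\it The weight is unchanged}. The new weight differs only by the replacement $\bn_{P_0}\to\xi(i)\bn_{P_0}$. Hence whp $|\tilde\varrho-\varrho|\le Cx^{-p\alpha\min(1,2\beta)}$.\medskip

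\noindent{\it The near spin is unchanged}. Write $W=W_\Delta=B'A^{-1}=A'^{-1}B$, where $A,A'$ have zeros $E^-$ and $B,B'$ have zeros $E^+$. Here $A$ is a left factor of $T_{P_0}$, so it is common to both configurations. Thus $\tilde WW^{-1}=\tilde B'B'^{-1}$ is analytic except at the positive points and their conjugates.

On the other hand, $B$ is a right factor of $U$. Writing $U=VB$ and $\tilde U=\tilde V\tilde B$, we get
\[
\tilde W\xi^{-1}W^{-1}=\tilde A'^{-1}\tilde V^{-1}gVA',
\]
which is analytic at exactly those points. We join the two expressions by the $\bar\partial$ method \cite{dbar}. With $\phi$ from Lemma~\ref{cut}, put
\[
Z=1+\phi(\xi^{-1}-1),\qquad\mathcal N=\tilde WZW^{-1}.
\]
Then $\mathcal N$ is locally Lipschitz on $\mathbb C$, tends to $1$ at infinity, and satisfies
\begin{equation}
\bar\partial\mathcal N=\mathcal N\mathcal R,\qquad\mathcal R=WZ^{-1}(\xi^{-1}-1)W^{-1}\,\bar\partial\phi .
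\end{equation}
Since $\|W\|\|W^{-1}\|=\|\hat W\|^2$, Lemmas~\ref{cut} and \ref{couple} give $\|\mathcal R\|\le x^{C-p\alpha}$, with support in $|z|\le2/\kappa$. The exponent $C$ does not depend on $p$, which enters the box only through $r\le x$ additional factors. For large $p$, the formula
\[
\mathcal N(z)=1+\frac1\pi\int\frac{\mathcal N(z')\mathcal R(z')}{z-z'}\,d^2z'
\]
shows first that $\|\mathcal N\|\le2$, and then that the coefficient of $1/z$ at infinity is $O(x^{C-p\alpha})$.

That coefficient is $h-\tilde h$, where $h$ is the signed sum of $(\Im\nu)a$ along a path from $P_0$ to $P_0+\Delta$. The difference of $h$ between our two choices of $\Delta$ is $S_{\rm near}$. Hence $|\tilde S_{\rm near}-S_{\rm near}|\le x^{C-p\alpha}$, outside events of negligible probability under the true law or the coupling.\medskip

\noindent{\it The far spin is rotated}. Let $T'_n$ be the product of the first $n$ spins of $U'$, and let $K_n$ be the left factor of $T_n'K$ with zeros $\nu_1,\dots,\nu_r$. By conservation of the weighted sum of axes, $S_{\rm far}$ is the $\ell$th spin of $U'$ plus the difference of the weighted axis sums of $K_{\ell-1}$ and $K_\ell$.

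The image of $K_n(\nu_k)$ is the image of $K(\nu_k)$ transported by $T_n'(\nu_k)$. For $n=\ell-1,\ell$, Lemma~\ref{mean} gives whp
\[
\log\|\hat T'_n(\nu_k)\|\ge cx\sigma^2=cx^{2\alpha}.
\]
The spins $U'$ are rotation invariant and independent of $(K,\tilde K)$. So whp the transported images for $K$ and for $g^{-1}\tilde Kg$ differ by an angle at most $e^{-cx^{2\alpha}}$.

These $r$ lines determine $K_n$, by removing one left factor at a time. The zeros have relative spacing of order at least $1/x$, so each removal has Lipschitz constant at most $x^C$. The total loss $x^{Cr}$ is negligible compared with $e^{cx^{2\alpha}}$. Therefore whp $\tilde S_{\rm far}=gS_{\rm far}g^{-1}+O(e^{-x^\alpha})$.\medskip

Choose $p$ large enough that all three errors are $O(x^{-M})$. Then
\[
\E_0\big[\varrho\,S^{(z)}_{\rm near}S^{(z)}_{\rm far}\big]=\E_0\big[\tilde\varrho\,\tilde S^{(z)}_{\rm near}\tilde S^{(z)}_{\rm far}\big]=-\E_0\big[\varrho\,S^{(z)}_{\rm near}S^{(z)}_{\rm far}\big]+O(x^{-M}).
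\]
The left side is thus $O(x^{-M})$, and Lemma~\ref{time} gives \eqref{main}. \qed

\section{Moments and the step initial condition}\label{step}

The static spin correlation is $\frac13[\beta/(\beta+2)]^{|x|}$. Its Fourier transform is at most $\chi=(\beta+1)/3$. By the Cauchy-Schwarz inequality, every finitely supported $F$ satisfies
\[
\Big|\sum_xF(x)\Css(x,t)\Big|\le\chi\int_{-\pi}^\pi|\hat F(k)|\,\frac{dk}{2\pi}.
\]
Take $F(x)=|x|^n$, cut off smoothly at $|x|\asymp R=t^{2/3+\eta}$. The right side is $O(R^n)$, and the theorem controls the remainder. Hence for every $n\ge1$, $\eta>0$ and $t\geq1$, the $n$th moment converges absolutely and
\begin{equation}\label{mom}
\Big|\sum_x|x|^n\,\Css(x,t)\Big|\le C\,t^{2n/3+\eta}.
\end{equation}
The case $n=2$ is the classical counterpart of the upper bound in \cite{takasan}. The higher moments are the ones that would detect a small fast component.

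Now prepare the chain in a field $h_0$ for $x>0$ and $-h_0$ for $x\le0$, as in \cite{das}. The currents $J_j$ are uncorrelated and square integrable. By \eqref{eom}, the sum of $\Css$ against a smooth cutoff of width $R$ changes by at most $CtR^{-1/2}$ in time $t$, so $\sum_x\Css(x,t)=\chi$. To first order in $h_0$, the magnetization profile is therefore
\begin{equation}
\beta h_0\Big[\chi-2\sum_{j\ge x}\Css(j,t)\Big]=\beta h_0\big[\chi\operatorname{sgn}x+O(|x|^{-M})\big]\qquad\text{for }|x|\ge t^{2/3+\eta}.
\end{equation}
Outside the cone, the two plateaus are undisturbed to every power of the distance.

\section{Conclusions}\label{conc}

We have shown that spin correlations in the isotropic ILLL chain are confined to a superdiffusive cone. The result concerns the continuous-time dynamics and covers every $\beta>0$, including the value simulated in \cite{das}. It rules out any scaling function with a power-law tail in \eqref{scaling} for $z=3/2$, provided that form is understood to hold uniformly in the tails. It also shows that $\Css(vt,t)$ decays faster than every power of $t$ along each ray $v\ne0$. Table~\ref{tab} compares these statements with the KPZ prediction.

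\begin{table}[h]
\caption{Spin transport in the isotropic ILLL chain at zero magnetization. The exponents $M$ and $\eta>0$ are arbitrary.}\label{tab}
\begin{ruledtabular}
\begin{tabular}{lll}
Quantity & KPZ prediction & Proved here\\ \hline
$\Css(x,t)$ for $|x|\ge t^{2/3+\eta}$ & $\exp(-c|x|^3/t^2)$ & $O(|x|^{-M})$\\
$\Css(vt,t)$ for $v\neq0$ & exponential decay in $t$ & $O(t^{-M})$\\
$n$th spatial moment & $t^{2n/3}$ & $O(t^{2n/3+\eta})$\\
\end{tabular}
\end{ruledtabular}
\end{table}

We have proved upper bounds only. We have not obtained the cubic exponential, nor decided whether the scaling function equals $f_{\rm KPZ}$. In our argument the order $p$ to which the rotation is hidden is fixed before $x\to\infty$. A version of Lemma~\ref{couple} with $p$ growing like $x^3/t^2$ would be the natural first step toward the predicted tail.

\begin{thebibliography}{99}
\bibitem{ishimori} Y. Ishimori, J. Phys. Soc. Jpn. \textbf{51}, 3417 (1982); L. D. Faddeev and L. A. Takhtajan, \emph{Hamiltonian Methods in the Theory of Solitons} (Springer, 1987).
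\bibitem{PZ} T. Prosen and B. \v{Z}unkovi\v{c}, Phys. Rev. Lett. \textbf{111}, 040602 (2013).
\bibitem{das} A. Das, M. Kulkarni, H. Spohn, and A. Dhar, Phys. Rev. E \textbf{100}, 042116 (2019).
\bibitem{PS} M. Pr\"ahofer and H. Spohn, J. Stat. Phys. \textbf{115}, 255 (2004).
\bibitem{LZP} M. Ljubotina, M. \v{Z}nidari\v{c}, and T. Prosen, Phys. Rev. Lett. \textbf{122}, 210602 (2019).
\bibitem{KP} \v{Z}. Krajnik and T. Prosen, J. Stat. Phys. \textbf{179}, 110 (2020).
\bibitem{takeuchi} K. A. Takeuchi, K. Takasan, O. Busani, P. L. Ferrari, R. Vasseur, and J. De Nardis, Phys. Rev. Lett. \textbf{134}, 097104 (2025).
\bibitem{GV} S. Gopalakrishnan and R. Vasseur, Phys. Rev. Lett. \textbf{122}, 127202 (2019); J. De Nardis, S. Gopalakrishnan, E. Ilievski, and R. Vasseur, Phys. Rev. Lett. \textbf{125}, 070601 (2020).
\bibitem{takasan} K. Takasan, arXiv:2612.51189.
\bibitem{cao} S. Cao, X. Yu, and X. Li, Hexagon 2612.10412, as reported in \cite{takasan}.
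\bibitem{KUD} J. Kethepalli, A. Urilyon, and J. De Nardis, arXiv:2611.33274.
\bibitem{MW} N. D. Mermin and H. Wagner, Phys. Rev. Lett. \textbf{17}, 1133 (1966).
\bibitem{aggarwal} A. Aggarwal, arXiv:2503.08018; A. Aggarwal and M. Nicoletti, arXiv:2604.14346.
\bibitem{AKV} Y. Angelopoulos, R. Killip, and M. Visan, arXiv:1807.08801.
\bibitem{KS} V. B. Kuznetsov and E. K. Sklyanin, J. Phys. A \textbf{31}, 2241 (1998).
\bibitem{BE} P. Borwein and T. Erd\'elyi, \emph{Polynomials and Polynomial Inequalities} (Springer, 1995), Sec. 5.1.
\bibitem{newman} M. H. A. Newman, \emph{Elements of the Topology of Plane Sets of Points}, 2nd ed. (Cambridge University Press, 1951), Ch. V.
\bibitem{levin} B. Ya. Levin, \emph{Distribution of Zeros of Entire Functions} (American Mathematical Society, 1964), Ch. I, Theorem 11.
\bibitem{yamabe} H. Yamabe, Osaka Math. J. \textbf{2}, 13 (1950).
\bibitem{dbar} P. Deift and X. Zhou, Ann. Math. \textbf{137}, 295 (1993); K. T.-R. McLaughlin and P. D. Miller, Int. Math. Res. Pap. \textbf{2006}, 48673 (2006).
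\end{thebibliography}

\end{document}
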